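\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bp}{\bar{\partial}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Id}{Id}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\setlist{leftmargin=*}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}
\title[A Donaldson-Uhlenbeck-Yau theorem for shrinking solitons]{A Donaldson-Uhlenbeck-Yau theorem for shrinking gradient K\"ahler-Ricci solitons}
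\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete shrinking gradient K\"ahler-Ricci soliton. We show that an equivariant holomorphic vector bundle on $M$ carries a finite energy self-similar solution of Donaldson's heat flow if and only if it is polystable, the slope being computed on the zero set of the soliton vector field. No curvature bound or asymptotic model is required. The result holds on any K\"ahler manifold, complete or not, with a Killing potential that is proper, bounded below, and has compact critical set. We deduce a Bogomolov inequality, and a Miyaoka-Yau inequality for shrinking solitons whose equality cases are $\C^{n}$ and $\mathbb{P}^{n}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A \emph{shrinking gradient K\"ahler-Ricci soliton} consists of a complete K\"ahler manifold $(M,g,J,\omega)$ and a function $f\in C^{\infty}(M)$ whose gradient $X=\nabla^{g}f$ is real holomorphic and for which
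\begin{equation}\label{krs}
\rho_{\omega}+i\partial\bp f=\omega.
\end{equation}
Here $\rho_{\omega}$ is the Ricci form. If $\phi_{t}$, $t<0$, are the diffeomorphisms generated by $X/(-2t)$, then $\omega(t)=(-t)\phi_{t}^{*}\omega$ solves the K\"ahler-Ricci flow. Such solutions model the Type I singularities of this flow.

The existence of these metrics is expected to be an algebraic matter. Sun and Zhang \cite{SZ} proved that $M$ is a polarised Fano fibration and conjectured that such a fibration carries a soliton precisely when it is K-polystable; see \cite{EZ} for uniqueness and K-polystability, and \cite{BCCD,WZ} for existence results. A direct approach by the continuity method was begun by Cifarelli, Conlon, and Deruelle \cite{CCD}. They identify a central difficulty of the non-compact problem: the drift term $X$ is unbounded, and there is no evident a priori bound on the $X$-derivative of the unknown.

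This article treats the corresponding problem for vector bundles. Let $E\to M$ be a holomorphic vector bundle to which $X$ lifts. For a Hermitian metric $h$ on $E$ with Chern curvature $F_{h}$, write $\Theta_{h}=iF_{h}$ and $\Phi_{h}=\frac{1}{2}h^{-1}\Lie_{X}h$. We call $h$ a \emph{soliton metric} if
\begin{equation}\label{HE}
K_{h}:=\tr_{\omega}\Theta_{h}+\Phi_{h}=\lambda\Id_{E}\qquad\textrm{for some $\lambda\in\R$}.
\end{equation}
Equivalently, $h(t)=(-t)^{\lambda}\phi_{t}^{*}h$ solves Donaldson's heat flow $h^{-1}\partial_{t}h=-\tr_{\omega(t)}\Theta_{h}$ over the K\"ahler-Ricci flow $\omega(t)$. When $E=T^{1,0}M$ and $h=g$, equation \eqref{HE} with $\lambda=1$ is \eqref{krs}. We determine exactly when \eqref{HE} can be solved, on every shrinking soliton and in every dimension.

\subsection{Main result}
The soliton equation on $M$ plays no role in the proof. We need only the following.
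\begin{itemize}
\item[(H)] $(M,\omega)$ is a connected K\"ahler manifold of complex dimension $n$ on which a compact torus $T$ acts by holomorphic isometries. The function $f\in C^{\infty}(M)$ is $T$-invariant, proper, and bounded below. The vector field $X=\nabla^{g}f$ has compact zero set, and $JX$ lies in the Lie algebra of $T$.
\end{itemize}
The measure $e^{-f}\omega^{n}$ is then finite (Lemma \ref{growth}), and we write $\mu$ for its normalisation to mass one. Bundles are always $T$-equivariant, and metrics and subsheaves are always $T$-invariant.

Localisation at the zeros of $X$ assigns a number $\langle\alpha\rangle$ to each equivariant cohomology class $\alpha$; see Section \ref{forms}. If the zeros $p$ are isolated and $w_{1}(p),\ldots,w_{n}(p)$ are the eigenvalues of $\nabla X$ on $T^{1,0}_{p}M$, then
$$\langle\alpha\rangle=\frac{\sum_{p}m_{p}\,\alpha(p)}{\sum_{p}m_{p}},\qquad m_{p}:=\frac{e^{-f(p)}}{w_{1}(p)\cdots w_{n}(p)}.$$
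We set $\deg E:=\langle c_{1}(E)\rangle$ and define slope stability with respect to this degree. It depends on $(\omega,f)$ only through their equivariant cohomology class. Our main result is the following.

\begin{mtheorem}\label{mainthm}
Assume \textnormal{(H)} and let $E\to M$ be a holomorphic vector bundle of rank $r$.
\begin{enumerate}
\item If $E$ admits a soliton metric $h$ with $\Phi_{h}\in L^{1}(\mu)$, then $E$ is polystable and $\lambda=\deg E/r$. Any two such metrics differ by an equivariant holomorphic automorphism of $E$.
\item If $E$ is polystable, then it admits a soliton metric $h$ with $\Theta_{h},\Phi_{h}\in L^{2}(\mu)$. Its energy is
\begin{equation}\label{energy}
\int_{M}|\Theta_{h}|^{2}\,d\mu=r\lambda^{2}+\langle2c_{2}(E)-c_{1}(E)^{2}\rangle.
\end{equation}
\item If $E$ is semistable, then
$$\langle2r\,c_{2}(E)-(r-1)c_{1}(E)^{2}\rangle\geq0.$$
For polystable $E$, equality holds if and only if the metric in \textnormal{(ii)} is projectively flat.
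\end{enumerate}
\end{mtheorem}

Some integrability is needed in (i). On the Gaussian soliton $\C$, the equation $\Delta_{\omega}u-\frac{1}{2}X\cdot u=1$ has a smooth radial solution. So, without a condition at infinity, a sum of two line bundles of different degrees would carry a soliton metric.

Hypothesis (H) also covers spaces unrelated to the Ricci flow, for instance smooth moduli spaces of Higgs bundles with Hitchin's Morse function. For solitons, we obtain:

\begin{mcorollary}\label{corB}
Let $(M,g,X)$ be a shrinking gradient K\"ahler-Ricci soliton of complex dimension $n$, and let $T$ be the closure of the flow of $JX$. Then:
\begin{enumerate}
\item Theorem \ref{mainthm} holds on $M$, with no assumption on the curvature.
\item The bundle $T^{1,0}M$ is polystable of slope $1$. It is stable if $g$ has irreducible holonomy.
\item If $n\geq2$, then
$$2(n+1)\langle c_{2}(M)\rangle\geq(n-1)\langle c_{1}(M)^{2}\rangle+n(n-1).$$
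Equality holds precisely for the Gaussian soliton on $\C^{n}$ and the Fubini-Study metric on $\mathbb{P}^{n}$.
\end{enumerate}
\end{mcorollary}

When $X=0$, one has $\langle c_{1}^{2}\rangle=n(n-1)$ and (iii) is the classical Miyaoka-Yau inequality for a K\"ahler-Einstein Fano manifold.

In the toric setting of \cite{CCD}, the criterion reduces to linear algebra. Let $P$ be the moment polyhedron of a toric soliton, with facets $P_{i}$ and lattice measure $d\sigma$ on each, and write $f=\langle b,x\rangle$ on $P$. By Klyachko's theorem \cite{Kly}, a toric vector bundle is described by a vector space $V$ with one decreasing filtration $(V^{i}(j))_{j\in\mathbb{Z}}$ for each facet.

\begin{mcorollary}\label{corC}
Let $M$ be a toric shrinking gradient K\"ahler-Ricci soliton with real torus $T$, and let $E$ be a toric vector bundle on $M$. For a subspace $0\neq W\subseteq V$, set
$$\ell(W):=\frac{1}{\dim W}\sum_{i,\,j}d_{i}\,j\dim\frac{W\cap V^{i}(j)}{W\cap V^{i}(j+1)},\qquad d_{i}:=\frac{\int_{P_{i}}e^{-\langle b,x\rangle}d\sigma}{\int_{P}e^{-\langle b,x\rangle}dx}.$$
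Then $E$ admits a soliton metric of finite energy if and only if $V$ is a direct sum of filtered spaces $V_{a}$ with $\ell(V_{a})=\ell(V)$ and $\ell(W)<\ell(V)$ for all $0\neq W\subsetneq V_{a}$.
\end{mcorollary}

Example \ref{bccd} works this out on the blowup of $\C\times\mathbb{P}^{1}$ at a point, the manifold that motivated \cite{CCD}. We stress that our results concern the bundle problem only. They do not solve the Aubin path of \cite{CCD} at $t=1$, and they do not prove the conjecture of \cite{SZ}.

For compact $M$ and $X=0$, parts (i) and (ii) of Theorem \ref{mainthm} are the theorem of Donaldson and Uhlenbeck-Yau \cite{Don,UY}. For compact $M$ and general $X$, equation \eqref{HE}, the correspondence with weighted stability, and a weighted Kobayashi-L\"ubke inequality are due to Hallam and Lahdili \cite{HL}, who build on Inoue's equivariant intersection numbers \cite{Ino}. This is the closest earlier work; see also \cite{GKO} for the unweighted equivariant case. On non-compact manifolds, the basic results are those of Simpson \cite{Sim} and Mochizuki \cite{Moc}. We borrow the perturbed equation from \cite{UY}, the starting point of the continuity path from \cite{LT}, and from \cite{Sim} both the exhaustion by boundary value problems and the construction of destabilising subsheaves. The following points are specific to the present setting.
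\begin{itemize}
\item In \cite{Sim,Moc}, stability is defined relative to a chosen metric on $E$, and the solution is uniformly equivalent to that metric. Here stability involves no metric on $E$, and the behaviour of the solution at infinity is not prescribed.
\item Those papers assume a pointwise bound on the mean curvature of the background metric, together with a global mean value inequality. Under (H) there is no pointwise information at infinity. Instead, localisation shows that a flow-invariant metric has integrable mean curvature.
\item We solve on $\{f\leq N\}$ with the boundary condition $\Phi_{h}=0$. All Chern-Simons boundary terms then vanish identically, so the energy is bounded independently of $N$. This controls $\Phi_{h}$, the analogue of the troublesome $X$-derivative in \cite{CCD}.
\item The perturbation term is supported in a fixed compact set and is used twice. The first use corrects the background metric to an exact solution near infinity. The second brings in stability.
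\end{itemize}

\subsection{Outline of paper}
Section \ref{prelim} fixes notation and defines stability. In Section \ref{background}, we construct a background metric and prove the Chern-Weil formula. Theorem \ref{mainthm}(i) follows in Section \ref{necessity}. Section \ref{neumann} solves the boundary value problem by a continuity method. Section \ref{estimates} contains the estimates that are uniform along the exhaustion, and completes the proof of Theorem \ref{mainthm}. The corollaries are proved in Section \ref{applications}.

\section{Preliminaries}\label{prelim}

We assume (H) throughout. Write $\Delta_{\omega}=\tr_{\omega}i\partial\bp$ and $\Delta_{f}=\Delta_{\omega}-\frac{1}{2}X$. The latter operator is symmetric with respect to $\mu$. The squared norm of a form is the sum of the squared norms of its components in a unitary coframe, so that $|\omega|^{2}=n$.

Fix a smooth non-increasing function $\gamma:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put $\gamma_{R}(y):=\gamma(y-R)$. Since $\gamma_{R}(f)$ has compact support, every smooth function $u$ satisfies
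\begin{equation}\label{parts}
\int_{M}\gamma_{R}(f)\,\Delta_{f}u\,d\mu=-\frac{1}{2}\int_{M}\gamma_{R}'(f)\,X\cdot u\,d\mu.
\end{equation}

\subsection{Equivariant bundles}
The field $JX$ lifts to a real holomorphic, fibrewise linear vector field on the total space of $E$. Multiplying by $-J$ gives a lift of $X$. For a metric $h$ with Chern connection $\nabla$, we then have
\begin{equation}\label{Phi}
\Phi_{h}=\nabla_{X}-\Lie_{X}=-i(\nabla_{JX}-\Lie_{JX}),\qquad\iota_{JX}\Theta_{h}=\nabla\Phi_{h}.
\end{equation}
The endomorphism $\Phi_{h}$ is self-adjoint because $h$ is invariant. The last identity holds for every invariant connection, if $\Phi$ is defined to be $-i(\nabla_{JX}-\Lie_{JX})$.

For a $(1,0)$-form $\beta$, put $\delta\beta:=\tr_{\omega}(i\bp\beta)+\beta(X)$. On invariant functions, $\delta\partial=-\Delta_{f}$. If $k$ and $h$ are metrics and $H=k^{-1}h$, then
\begin{equation}\label{difference}
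\Phi_{h}=\Phi_{k}+(H^{-1}\partial_{k}H)(X),\qquad K_{h}=K_{k}+\delta(H^{-1}\partial_{k}H).
\end{equation}
The endomorphism $s=\log H$ is self-adjoint for both metrics, and $|s|^{2}=\tr s^{2}$. At a given point, choose a $k$-unitary basis $(e_{a})$ of eigenvectors of $s$, with eigenvalues $s_{a}$. Let $(\bp s)_{a}^{b}$ be the component of $\bp s$ taking $e_{a}$ to $e_{b}$, and define
$$Q(s):=\sum_{a,\,b}\Psi(s_{a},s_{b})\,|(\bp s)_{a}^{b}|^{2},\qquad\Psi(x,y):=\int_{0}^{1}e^{t(y-x)}\,dt.$$

\begin{lemma}\label{basic}
With this notation,
\begin{align}
\tr\big(s(K_{h}-K_{k})\big)&=-\tfrac{1}{2}\Delta_{f}|s|^{2}+Q(s),\label{id1}\\
\tr\big(s(\Phi_{h}-\Phi_{k})\big)&=\tfrac{1}{4}X\cdot|s|^{2},\label{id2}\\
\big|\partial|s|^{2}\big|^{2}&\leq4|s|^{2}Q(s).\label{kato}
\end{align}
In particular, suppose that $K_{h}-\lambda+\chi s=0$ for a function $\chi\geq0$. Then, weakly,
\begin{equation}\label{sub}
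-\Delta_{f}|s|+\chi|s|\leq|K_{k}-\lambda|_{k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta=H^{-1}\partial_{k}H$. Then $\tr(s\beta)=\frac{1}{2}\partial|s|^{2}$, which gives \eqref{id2}. By the Leibniz rule,
$$\tr(s\,\delta\beta)=\delta\tr(s\beta)+\tr_{\omega}\tr(i\beta\wedge\bp s).$$
The last term equals $Q(s)$ because $\beta=\int_{0}^{1}e^{-ts}(\partial_{k}s)e^{ts}\,dt$. This proves \eqref{id1}. Inequality \eqref{kato} follows from $\bp|s|^{2}=2\sum_{a}s_{a}(\bp s)_{a}^{a}$ and $\Psi(x,x)=1$. For \eqref{sub}, apply \eqref{id1} and \eqref{kato} to $(\varepsilon^{2}+|s|^{2})^{1/2}$ and let $\varepsilon\to0$.
\end{proof}

\subsection{Equivariant forms and stability}\label{forms}
On invariant differential forms, let $d_{X}:=d-\iota_{JX}$. Since $\iota_{JX}\omega=-df$, the form $\omega-f$ is $d_{X}$-closed. So is
$$v(f-\omega):=\sum_{j}\frac{(-1)^{j}}{j!}v^{(j)}(f)\,\omega^{j}$$
for every $v\in C^{\infty}(\R)$, and this form has compact support if $v$ vanishes near $+\infty$. By \eqref{Phi}, invariant polynomials in $\Theta_{h}+\Phi_{h}$ are $d_{X}$-closed as well. Omitting the usual powers of $2\pi$, we define the equivariant Chern classes by
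$$\sum_{j}t^{j}c_{j}(E)=\big[\det\big(\Id+t(\Theta_{h}+\Phi_{h})\big)\big].$$

The localisation formula \cite[Theorem 7.13]{BGV} states that a compactly supported $d_{X}$-closed form $\alpha$ satisfies
\begin{equation}\label{ABBV}
\int_{M}\alpha=\sum_{Z}\int_{Z}\frac{\alpha}{e_{Z}}.
\end{equation}
Here $Z$ runs over the finitely many components of $\{X=0\}$, and $e_{Z}$ is the equivariant Euler form of the normal bundle. At an isolated zero, $e_{Z}=(2\pi)^{-n}w_{1}\cdots w_{n}$. For an arbitrary $d_{X}$-closed form $\alpha$, we define
$$\langle\alpha\rangle:=\frac{1}{\mathcal{V}}\sum_{Z}\int_{Z}\frac{\alpha\,e^{\omega-f}}{e_{Z}},\qquad\mathcal{V}:=\sum_{Z}\int_{Z}\frac{e^{\omega-f}}{e_{Z}}.$$
These numbers depend only on the classes of $\alpha$ and $\omega-f$. We will see in Lemma \ref{integral} that $\mathcal{V}>0$.

\begin{definition}
For a saturated coherent analytic subsheaf $S\subseteq E$, set $\deg S:=\langle c_{1}(\det S)\rangle$, and call $\deg S/\rk S$ its \emph{slope}. The bundle $E$ is \emph{stable} if every $T$-invariant such $S$ with $0<\rk S<\rk E$ has strictly smaller slope than $E$, and \emph{semistable} if none has strictly larger slope. It is \emph{polystable} if it is an equivariant direct sum of stable bundles of equal slope.
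\end{definition}

Finally, we record the top degree parts
\begin{equation}\label{top}
\begin{split}
\big[\tr(\Theta_{h}+\Phi_{h})\,e^{\omega-f}\big]_{2n}&=\tr K_{h}\;e^{-f}\frac{\omega^{n}}{n!},\\
\big[\tr\big((\Theta_{h}+\Phi_{h})^{2}\big)e^{\omega-f}\big]_{2n}&=\big(|K_{h}|^{2}-|\Theta_{h}|^{2}\big)e^{-f}\frac{\omega^{n}}{n!}.
\end{split}
\end{equation}
The second uses the identity $\tr(\Theta\wedge\Theta)\wedge\frac{\omega^{n-2}}{(n-2)!}=(|\tr_{\omega}\Theta|^{2}-|\Theta|^{2})\frac{\omega^{n}}{n!}$.

\section{Construction of a background metric}\label{background}

Fix $c$ larger than every critical value of $f$ and let $\Sigma:=\{f=c\}$. (If $M$ is compact, then $\Sigma$ and all boundaries below are empty.) As $f$ is proper, the backward flow of $X$ defines an equivariant deformation retraction $p:\{f\geq c\}\to\Sigma$. In particular, the compact sets $M_{N}:=\{f\leq N\}$ are connected for $N\geq c$. On $\{f\geq c\}$, define
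$$\eta:=p^{*}(\omega|_{\Sigma}).$$
This form is closed, invariant under $T$ and $X$, and annihilated by $X$ and $JX$. Along $\Sigma$, it agrees with $\omega$ on $\{X,JX\}^{\perp}$. Since the flow of $X$ is holomorphic, $\eta$ is everywhere a semi-positive $(1,1)$-form whose kernel is spanned by $X$ and $JX$.

\begin{lemma}\label{growth}
For $0\leq j\leq n$, we have $\int_{\{c\leq f\leq R\}}\eta^{j}\wedge\omega^{n-j}=O(R^{n})$ as $R\to\infty$. Hence $e^{-f}\eta^{j}\wedge\omega^{n-j}$ is integrable on $\{f\geq c\}$.
\end{lemma}

\begin{proof}
On $\{f\geq c\}$, the form $\eta$ is the pullback by $p$ of the $d_{X}$-closed form $\omega-f+c$. The equivariant homotopy formula gives an invariant one-form $\beta$ with $\omega-f+c-\eta=d_{X}\beta$. Cutting off $\beta$ near $\Sigma$, we obtain a $d_{X}$-closed form $\tilde{\eta}$ on $M$ that equals $\eta$ outside $M_{c+1}$.

Let $v$ be the function with $(-1)^{n-j}v^{(n-j)}=\gamma_{R}$ that vanishes on $[R+1,\infty)$, and apply \eqref{ABBV} to $\tilde{\eta}^{j}\wedge v(f-\omega)$. On the interval $f(M_{c+1})$, the function $v$ and its derivatives are $O(R^{n})$. So the right-hand side of \eqref{ABBV} and the integral over $M_{c+1}$ are both $O(R^{n})$. Outside $M_{c+1}$, the integrand is the non-negative form $\gamma_{R}(f)\,\eta^{j}\wedge\omega^{n-j}/(n-j)!$. The lemma follows.
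\end{proof}

\begin{lemma}\label{integral}
We have $\mathcal{V}=\int_{M}e^{-f}\omega^{n}/n!$. Moreover, let $\alpha=\sum_{j}\alpha_{2j}$ be $d_{X}$-closed, with $\alpha_{2j}$ a $2j$-form, and suppose that each $e^{-f}\alpha_{2j}\wedge\omega^{n-j}$ is integrable. Then $\int_{M}\alpha\,e^{\omega-f}=\mathcal{V}\langle\alpha\rangle$.
\end{lemma}

\begin{proof}
Apply \eqref{ABBV} to $\alpha\wedge v_{R}(f-\omega)$, where $v_{R}(y)=\gamma_{R}(y)e^{-y}$. Each derivative of $v_{R}$ is bounded by $Ce^{-y}$ uniformly in $R$, so we may let $R\to\infty$ by dominated convergence. The case $\alpha=1$, which is allowed by Lemma \ref{growth}, gives the first assertion.
\end{proof}

\begin{prop}\label{h0}
Every bundle $E$ admits a metric $h_{0}$ with $\Phi_{h_{0}}=0$ outside $M_{c+1}$, for which $|K_{h_{0}}|$ and $|K_{h_{0}}|^{2}-|\Theta_{h_{0}}|^{2}$ lie in $L^{1}(\mu)$ and
$$\int_{M}\tr K_{h_{0}}\,d\mu=\deg E,\qquad\int_{M}\big(|K_{h_{0}}|^{2}-|\Theta_{h_{0}}|^{2}\big)d\mu=\langle c_{1}(E)^{2}-2c_{2}(E)\rangle.$$
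The same conclusions hold for $(\det E,\det h_{0})$.
\end{prop}

\begin{proof}
Take any invariant metric on $E$. Transport its restriction to $\Sigma$ along the lifted flow of $X$, and interpolate between the two metrics on $\{c\leq f\leq c+1\}$. This defines $h_{0}$.

Outside $M_{c+1}$, the curvature $\Theta:=\Theta_{h_{0}}$ is invariant under $X$. By \eqref{Phi} it is annihilated by $JX$, hence also by $X$, as it has type $(1,1)$. Compactness of $\Sigma$ now gives $|\Theta(\xi,\bar{\zeta})|\leq C|\xi|_{\eta}|\zeta|_{\eta}$ for all $(1,0)$-vectors $\xi,\zeta$. In an $\omega$-unitary frame in which $\eta$ is diagonal with entries $\eta_{j}$, this reads $|\Theta_{j\bar{l}}|\leq C\sqrt{\eta_{j}\eta_{l}}$. Therefore
$$|K_{h_{0}}|\leq C\sum_{j}\eta_{j},\qquad\big||K_{h_{0}}|^{2}-|\Theta|^{2}\big|=\Big|\sum_{j\neq l}\tr\big(\Theta_{j\bar{\jmath}}\Theta_{l\bar{l}}-\Theta_{j\bar{l}}\Theta_{l\bar{\jmath}}\big)\Big|\leq C\sum_{j\neq l}\eta_{j}\eta_{l}.$$
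Both right-hand sides are integrable by Lemma \ref{growth}. The formulae then follow from \eqref{top} and Lemma \ref{integral}. The same argument applies to $\det h_{0}$.
\end{proof}

\begin{prop}[Chern-Weil formula]\label{CW}
Let $h$ be a metric on $E$ with $K_{h},\Phi_{h}\in L^{1}(\mu)$. Let $S\subseteq E$ be a saturated subsheaf, and let $\pi$ be the orthogonal projection onto $S$, defined where $S$ is a subbundle. Then
$$\deg S=\int_{M}\big(\tr(\pi K_{h})-|\bp\pi|^{2}\big)\,d\mu.$$
\end{prop}

\begin{proof}
For a smooth metric $k$ on the line bundle $\det S$, put
$$I_{R}:=\int_{M}\big(\gamma_{R}(f)K_{k}-\gamma_{R}'(f)\Phi_{k}\big)\,d\mu.$$
Replacing $k$ by $e^{-u}k$ adds $\Delta_{f}u$ to $K_{k}$ and $-\frac{1}{2}X\cdot u$ to $\Phi_{k}$. By \eqref{parts}, $I_{R}$ is thus independent of $k$. Choosing $k$ as in Proposition \ref{h0}, we see that $I_{R}\to\deg S$.

The metric induced on $\det S$ by $h$ is $|\sigma|^{2}k$, where $\sigma:\det S\to\Lambda^{\rk S}E$ is the natural map. As $S$ is saturated, $\sigma$ vanishes only in codimension at least two. The function $\log|\sigma|^{2}$ is quasi-plurisubharmonic, so its complex Hessian has no mass on this set, and \eqref{parts} holds for it with pointwise derivatives. We may therefore compute $I_{R}$ using the induced metric. By the Gauss-Codazzi equation,
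$$I_{R}=\int_{M}\Big(\gamma_{R}(f)\big(\tr(\pi K_{h})-|\bp\pi|^{2}\big)-\gamma_{R}'(f)\tr(\pi\Phi_{h})\Big)d\mu.$$
Now let $R\to\infty$, using monotone convergence for the term $|\bp\pi|^{2}$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}(i): Polystability and uniqueness}\label{necessity}

Let $h$ solve \eqref{HE} with $\Phi_{h}\in L^{1}(\mu)$. By Proposition \ref{CW}, every saturated subsheaf satisfies
\begin{equation}\label{slope}
\deg S=\lambda\rk S-\int_{M}|\bp\pi|^{2}\,d\mu.
\end{equation}
Taking $S=E$ gives $\lambda=\deg E/r$, and so $E$ is semistable. If $S$ has slope $\lambda$, then $\pi$ is holomorphic and extends to all of $M$ by Hartogs' theorem. Being self-adjoint, it is parallel. Thus $E=S\oplus S^{\perp}$ holomorphically and equivariantly, and $h$ restricts to a soliton metric with integrable $\Phi$ on each summand. By induction on the rank, $E$ is polystable.

Let $h'$ be a second such metric. Put $s=\log(h^{-1}h')$ and $u=(1+|s|^{2})^{1/2}$. By \eqref{id1} and \eqref{kato},
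$$u\,\Delta_{f}u=Q(s)-|\partial u|^{2}\geq u^{-2}Q(s).$$
By \eqref{id2}, $|X\cdot u|\leq2(|\Phi_{h}|_{h}+|\Phi_{h'}|_{h'})$, which is integrable. Letting $R\to\infty$ in \eqref{parts}, we find that $Q(s)=0$. Hence $e^{s/2}$ is an equivariant holomorphic automorphism of $E$, and it pulls $h$ back to $h'$.\qed

\section{The boundary value problem}\label{neumann}

For $N>c+1$, let $\mathcal{H}_{N}$ denote the set of smooth invariant metrics $h$ on $E|_{M_{N}}$ with $\Phi_{h}=0$ along $\partial M_{N}$. It contains $h_{0}$. Since $X$ is normal to $\partial M_{N}$, this is a boundary condition of Neumann type. If $h,k\in\mathcal{H}_{N}$ and $s=\log(k^{-1}h)$, then $X\cdot|s|^{2}=0$ along $\partial M_{N}$ by \eqref{id2}. In that case, \eqref{sub} holds in the weak Neumann sense.

\subsection{The energy identity}
The next lemma is the reason for this choice of boundary condition.

\begin{lemma}\label{invariance}
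The integrals
$$\int_{M_{N}}\tr K_{h}\,d\mu\qquad\textrm{and}\qquad\int_{M_{N}}\big(|K_{h}|^{2}-|\Theta_{h}|^{2}\big)d\mu$$
do not depend on $h\in\mathcal{H}_{N}$. In particular, there is a constant $C$, independent of $N$ and $h\in\mathcal{H}_{N}$, such that
\begin{equation}\label{L2}
\int_{M_{N}}|\Theta_{h}|^{2}\,d\mu\leq C+\sup_{M_{N}}|K_{h}|^{2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a$ be the difference of the Chern connections of $h$ and $h_{0}$. Consider the invariant connections $\nabla^{t}=\nabla^{h_{0}}+ta$, with associated tensors $\Theta_{t}$ and $\Phi_{t}=(1-t)\Phi_{h_{0}}+t\Phi_{h}$. For $q=1,2$, the transgression formula reads
\begin{gather*}
\tr\big((\Theta_{h}+\Phi_{h})^{q}\big)-\tr\big((\Theta_{h_{0}}+\Phi_{h_{0}})^{q}\big)=d_{X}\tau,\\
\tau:=iq\int_{0}^{1}\tr\big(a\wedge(\Theta_{t}+\Phi_{t})^{q-1}\big)\,dt.
\end{gather*}
By \eqref{top} and Stokes' theorem, it suffices to show that $\int_{\partial M_{N}}\tau\wedge e^{\omega-f}=0$.

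The vector field $JX$ is tangent to $\partial M_{N}$ and has no zeros there. Along $\partial M_{N}$, we have $\Phi_{t}=0$ and $a(JX)=i(\Phi_{h}-\Phi_{h_{0}})=0$. Moreover, the forms $\iota_{JX}\Theta_{t}=\nabla^{t}\Phi_{t}$ and $\iota_{JX}\omega=-df$ pull back to zero on $\partial M_{N}$. So the pullback of $\tau\wedge e^{\omega-f}$ is annihilated by $JX$, and its top degree part vanishes.

Estimate \eqref{L2} follows by comparing $h$ with $h_{0}$ and using Proposition \ref{h0}.
\end{proof}

\subsection{Local estimates}
The equation that we solve is
\begin{equation}\label{perturbed}
K_{h}-\lambda+\chi\log(k^{-1}h)=0,
\end{equation}
where the metric $k$, the function $\chi\geq0$, and the constant $\lambda$ are given. The following is a version of \cite[Proposition 1]{BS} and \cite[Lemma 6.4]{Sim} that allows for the drift term.

\begin{lemma}\label{regularity}
Let $h_{j}$ solve \eqref{perturbed} with data $(k_{j},\chi_{j})$ that converge smoothly on compact sets.
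\begin{enumerate}
\item If the $h_{j}$ are locally uniformly equivalent to a fixed metric on an open set $U$, then a subsequence converges in $C^{\infty}_{\mathrm{loc}}(U)$.
\item If $h_{j}\in\mathcal{H}_{N}$ and the $h_{j}$ converge uniformly on $M_{N}$ to a continuous metric, then they converge in $C^{\infty}(M_{N})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a local holomorphic frame, \eqref{perturbed} takes the form
$$\Delta_{\omega}h=g^{a\bar{b}}(\partial_{\bar{b}}h)h^{-1}(\partial_{a}h)+O(1+|\nabla h|).$$
The boundary condition prescribes $X\cdot h$ as a linear function of $h$. By the $L^{p}$ and Schauder estimates, it is enough to bound $|\nabla h_{j}|$.

Suppose that this fails. Choose points by the usual point-picking argument, and rescale so that the gradient has norm one at the origin and at most two on larger and larger balls. By the $L^{p}$ estimates, a subsequence converges in $C^{1}_{\mathrm{loc}}$ to a non-constant metric $h_{\infty}$ on a trivial bundle. The limit is defined on $\C^{n}$, or possibly on a closed half-space in case (ii). In case (ii), equicontinuity of the $h_{j}$ forces $h_{\infty}$ to be constant, which is a contradiction.

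In case (i), $h_{\infty}$ and its inverse are bounded, and $h_{\infty}$ has vanishing mean curvature on $\C^{n}$. For each constant vector $\xi$, the function $h_{\infty}(\xi,\xi)$ is thus bounded and subharmonic, so it converges in mean over large balls to its supremum. By polarisation, $h_{\infty}$ converges in mean to a constant matrix $A$, and $h_{\infty}\leq A$. The same argument for the dual metric gives $h_{\infty}^{-1}\leq A^{-1}$. Hence $h_{\infty}=A$, again a contradiction.
\end{proof}

\subsection{The continuity path}
We will use the following standard fact. If $\chi\geq0$ is continuous and not identically zero on $M_{N}$, then $-\Delta_{f}+\chi$ with Neumann conditions satisfies the comparison principle and has an inverse that is bounded on $C^{0}(M_{N})$.

\begin{prop}\label{solve}
Let $k$ be a smooth invariant metric on $E|_{M_{N}}$, let $\lambda\in\R$, and let $\chi\geq0$ be a smooth invariant function on $M_{N}$ that is not identically zero. Then \eqref{perturbed} has a solution $h\in\mathcal{H}_{N}$.
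\end{prop}

\begin{proof}
Put $k_{0}:=h_{0}\exp(K_{h_{0}}-\lambda)$, $k_{t}:=(1-t)k_{0}+tk$, and $\chi_{t}:=1-t+t\chi$. For $t\in[0,1]$, consider
\begin{equation}\label{path}
K_{h}-\lambda+\chi_{t}s=0,\qquad s=\log(k_{t}^{-1}h),\qquad h\in\mathcal{H}_{N}.\tag{$\ast_{t}$}
\end{equation}
The background metric solves $(\ast_{0})$.

We first compute the variation $\dot{s}$ under variations $\dot{h}=h\theta$ and $\dot{k}_{t}=k_{t}\kappa$. In a $k_{t}$-unitary eigenbasis of $s$, and with $x=s_{a}-s_{b}$, its matrix entries are
$$\dot{s}_{ab}=\frac{x}{1-e^{-x}}\,\theta_{ab}-\frac{x}{e^{x}-1}\,\kappa_{ab}.$$
The matrices $(\kappa_{ab})$ and $(e^{x/2}\theta_{ab})$ are Hermitian. Since $\frac{x}{2}\coth\frac{x}{2}\geq1$ and $0<\frac{x}{2\sinh(x/2)}\leq1$, it follows that
$$\operatorname{Re}\tr(\theta\dot{s})\geq|\theta|_{h}^{2}-|\theta|_{h}|\kappa|_{k_{t}}.$$
Next, $\dot{K}_{h}=\delta\partial_{h}\theta$, and as in Lemma \ref{basic}, $\tr(\theta\,\delta\partial_{h}\theta)=-\frac{1}{2}\Delta_{f}|\theta|^{2}+|\bp\theta|^{2}$. The linearised boundary condition is $\nabla_{X}\theta=0$. Hence any solution of the linearisation of \eqref{path} satisfies, in the weak Neumann sense,
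\begin{equation}\label{linear}
-\Delta_{f}|\theta|+\chi_{t}|\theta|\leq\chi_{t}|\kappa|+|\dot{\chi}_{t}||s|.
\end{equation}

\emph{Openness.} After multiplying by $h$, \eqref{path} is an equation between invariant Hermitian forms. Its linearisation in $h$ at a solution is a lower order perturbation of a Neumann Laplacian, so it has index zero on H\"older spaces of invariant sections. It is injective, by \eqref{linear} with $\kappa=0$ and $\dot{\chi}_{t}=0$. The implicit function theorem therefore continues any solution smoothly in $t$.

\emph{Closedness.} Let $h(t)$, $t\in[0,t_{*})$, be the resulting path. We have $\chi_{t}\geq\min\{1,\chi\}$, so \eqref{linear} gives $\sup|\theta|\leq C(1+\sup|s|)$, with $C$ independent of $t$. Now $|s|$ is the distance between $k_{t}$ and $h(t)$ in the symmetric space of Hermitian metrics, and $|\theta|$ is the speed of $h(t)$ in that space. By Gr\"onwall's inequality, both are bounded. So $h(t)$ converges uniformly as $t\to t_{*}$, and by Lemma \ref{regularity}(ii), the limit is a smooth solution of $(\ast_{t_{*}})$.

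The path thus reaches $t=1$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}(ii) and (iii): A priori estimates}\label{estimates}

From now on, $\lambda:=\deg E/r$. Fix a smooth invariant function $\chi:M\to[0,1]$ with non-empty compact support $B$, and a relatively compact open set $B'\supset B$. We let $N$ run through the integers greater than $c+1$ for which $\overline{B'}\subset\{f<N\}$, and we pass to subsequences without comment. Constants are independent of $N$.

\subsection{Correcting the background metric}
This step makes no use of stability.

\begin{prop}\label{corrected}
There exist metrics $k_{N}\in\mathcal{H}_{N}$ and a constant $A$ such that $|K_{k_{N}}-\lambda|\leq A\chi$. Along a subsequence, $k_{N}$ converges in $C^{\infty}_{\mathrm{loc}}(M)$ to a metric $k$ with $K_{k},\Phi_{k}\in L^{2}(\mu)$.
\end{prop}

\begin{proof}
By Proposition \ref{solve}, there is $k_{N}\in\mathcal{H}_{N}$ with
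$$K_{k_{N}}-\lambda+\chi\log(h_{0}^{-1}k_{N})=0.$$
Let $w_{N}\geq0$ solve the Neumann problem $-\Delta_{f}w_{N}+\chi w_{N}=|K_{h_{0}}-\lambda|$ on $M_{N}$. By \eqref{sub}, $|\log(h_{0}^{-1}k_{N})|\leq w_{N}$. Integrating the equation for $w_{N}$ and using Proposition \ref{h0}, we obtain
$$\int_{M}\chi w_{N}\,d\mu\leq\int_{M}|K_{h_{0}}-\lambda|\,d\mu<\infty.$$
So $\inf_{B}w_{N}\leq C$. The Harnack inequality for the inhomogeneous equation then bounds $w_{N}$ uniformly on each compact set. This gives the constant $A$ and, by Lemma \ref{regularity}(i), the limit $k$.

The endomorphism $K_{k}$ is bounded. By \eqref{L2} and Fatou's lemma, $\Theta_{k}\in L^{2}(\mu)$. Hence $\Phi_{k}=K_{k}-\tr_{\omega}\Theta_{k}$ also lies in $L^{2}(\mu)$.
\end{proof}

\subsection{A priori $C^{0}$-estimate}
Put
$$\delta_{N}:=\int_{M_{N}}\tr(K_{h_{0}}-\lambda)\,d\mu,\qquad\varepsilon_{N}:=N^{-1}+|\delta_{N}|.$$
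Both tend to zero, by Proposition \ref{h0}. Applying Proposition \ref{solve} a second time, we find $h_{N}\in\mathcal{H}_{N}$ with
\begin{equation}\label{second}
K_{h_{N}}-\lambda+\varepsilon_{N}\chi s_{N}=0,\qquad s_{N}:=\log(k_{N}^{-1}h_{N}).
\end{equation}
Set $m_{N}:=\sup_{M_{N}}|s_{N}|$.

\begin{lemma}\label{localise}
We have
$$\varepsilon_{N}m_{N}\leq A,\qquad m_{N}\leq C\Big(1+\int_{B'}|s_{N}|\,d\mu\Big),\qquad\Big|\int_{M}\chi\tr s_{N}\,d\mu\Big|\leq1.$$
\end{lemma}

\begin{proof}
By \eqref{sub}, $-\Delta_{f}|s_{N}|+\varepsilon_{N}\chi|s_{N}|\leq A\chi$ in the weak Neumann sense. Comparison with the constant $A/\varepsilon_{N}$ gives the first bound. Outside $B$, the function $|s_{N}|$ is $\Delta_{f}$-subharmonic with Neumann conditions, so $m_{N}=\sup_{B}|s_{N}|$. The local mean value inequality on $B'$ then gives the second bound. For the third, integrate the trace of \eqref{second}. By Lemma \ref{invariance}, the result is $\delta_{N}+\varepsilon_{N}\int_{M}\chi\tr s_{N}\,d\mu=0$.
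\end{proof}

We now apply Simpson's argument \cite[Section 5]{Sim}. It works here because every term without a sign is supported in the fixed compact set $B$.

\begin{prop}\label{C0}
If $E$ is stable, then $m_{N}$ is bounded. If $E$ is semistable, then $\varepsilon_{N}m_{N}\to0$.
\end{prop}

\begin{proof}
Suppose that $m_{N}\to\infty$ and $\varepsilon_{N}m_{N}\to\nu\in[0,A]$ along a subsequence. It suffices to show that $E$ is not stable, and that it is not semistable if $\nu>0$.

Set $u_{N}:=s_{N}/m_{N}$, so that $|u_{N}|\leq1$. Integrating \eqref{id1} over $M_{N}$ and using \eqref{second}, we get
\begin{equation}\label{simpson}
\int_{M_{N}}\frac{Q(s_{N})}{m_{N}}\,d\mu+\int_{B}\tr\big(u_{N}(K_{k_{N}}-\lambda)\big)\,d\mu+\varepsilon_{N}m_{N}\int_{B}\chi|u_{N}|^{2}\,d\mu=0.
\end{equation}
The first integrand is a weighted sum of the squared components of $\bp u_{N}$. The component from the $x$-eigenspace of $u_{N}$ to the $y$-eigenspace has weight
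$$m_{N}\Psi(m_{N}x,m_{N}y)=\int_{0}^{m_{N}}e^{t(y-x)}\,dt.$$
As $m_{N}\to\infty$, this weight increases to $\Psi_{\infty}(x,y)$, which equals $(x-y)^{-1}$ for $x>y$ and $+\infty$ for $x\leq y$. It is also bounded below by a positive constant on $[-1,1]^{2}$.

Hence $u_{N}$ is bounded in $W^{1,2}_{\mathrm{loc}}$. A subsequence converges weakly in $W^{1,2}_{\mathrm{loc}}$, strongly in $L^{2}_{\mathrm{loc}}$, and almost everywhere to an invariant $k$-self-adjoint endomorphism $u$. By Lemma \ref{localise}, $u\neq0$ and $\int_{M}\chi\tr u\,d\mu=0$.

In \eqref{simpson}, replace the weight by the smaller continuous function $\int_{0}^{m}e^{t(y-x)}dt$ with $m$ fixed, and restrict the first integral to a fixed compact set. Let $N\to\infty$, using weak lower semicontinuity. Then let $m\to\infty$ and exhaust $M$. Writing $(\bp u)_{x}^{y}$ for the components of $\bp u$ between the eigenspaces of $u$, we obtain
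\begin{equation}\label{limit}
\int_{M}\sum_{x,\,y}\Psi_{\infty}(x,y)|(\bp u)_{x}^{y}|^{2}\,d\mu+\int_{M}\tr\big(u(K_{k}-\lambda)\big)\,d\mu+\nu\int_{M}\chi|u|^{2}\,d\mu\leq0.
\end{equation}

In particular, $(\bp u)_{x}^{y}=0$ almost everywhere when $x\leq y$. The case $x=y$ shows that $\tr u^{q}$ is constant for every $q$, so the eigenvalues $a_{1}<\cdots<a_{l}$ of $u$ are constant. Since $\tr u=0$ and $u\neq0$, we have $l\geq2$.

For $1\leq j<l$, let $\pi_{j}$ be the projection onto the sum of the eigenspaces of $a_{1},\ldots,a_{j}$. It is a polynomial in $u$, so it lies in $W^{1,2}_{\mathrm{loc}}$. The vanishing above gives $(\Id-\pi_{j})\bp\pi_{j}=0$. By the regularity theorem of Uhlenbeck and Yau \cite[Section 7]{UY}, an orthogonal projection with these two properties is almost everywhere the projection onto a saturated coherent subsheaf $S_{j}$. This subsheaf is invariant because $\pi_{j}$ is, and $0<\rk S_{j}<r$. We have
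$$u=a_{l}\Id-\sum_{j}(a_{j+1}-a_{j})\pi_{j},\qquad\sum_{x>y}\frac{|(\bp u)_{x}^{y}|^{2}}{x-y}=\sum_{j}(a_{j+1}-a_{j})|\bp\pi_{j}|^{2}.$$

By Proposition \ref{corrected}, the Chern-Weil formula of Proposition \ref{CW} applies to $k$. Using it for $E$ and for each $S_{j}$, we rewrite \eqref{limit} as
$$\sum_{j}(a_{j+1}-a_{j})\big(\lambda\rk S_{j}-\deg S_{j}\big)\leq-\nu\int_{M}\chi|u|^{2}\,d\mu.$$
Here $|u|$ is a positive constant. So some $S_{j}$ has slope at least $\lambda$, and if $\nu>0$, then some $S_{j}$ has slope strictly greater than $\lambda$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{mainthm}}
For (ii), we may treat each stable summand separately, so assume that $E$ is stable. By Proposition \ref{C0} and Lemma \ref{regularity}(i), a subsequence of $h_{N}$ converges in $C^{\infty}_{\mathrm{loc}}(M)$ to a metric $h$. By \eqref{second}, $K_{h}=\lambda\Id$. Estimate \eqref{L2} and Fatou's lemma give $\Theta_{h}\in L^{2}(\mu)$, and hence $\Phi_{h}=\lambda-\tr_{\omega}\Theta_{h}\in L^{2}(\mu)$. Lemma \ref{integral} now applies to $\tr((\Theta_{h}+\Phi_{h})^{2})$, and \eqref{top} gives \eqref{energy}.

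For (iii), let a circle denote the trace-free part of an endomorphism. Apply Lemma \ref{invariance} and Proposition \ref{h0} to both $E$ and $\det E$. This gives
$$\langle2r\,c_{2}(E)-(r-1)c_{1}(E)^{2}\rangle=\lim_{N\to\infty}r\int_{M_{N}}\big(|\Theta_{h_{N}}^{\circ}|^{2}-|K_{h_{N}}^{\circ}|^{2}\big)\,d\mu.$$
If $E$ is semistable, then $|K_{h_{N}}^{\circ}|\leq\varepsilon_{N}m_{N}\to0$, so the limit is non-negative. If $E$ is polystable and $h$ is the metric of (ii), then by Lemma \ref{integral} the left-hand side equals $r\int_{M}|\Theta_{h}^{\circ}|^{2}\,d\mu$. This vanishes exactly when $h$ is projectively flat.\qed

\section{Proof of Corollaries \ref{corB} and \ref{corC}: Shrinking solitons}\label{applications}

\subsection{The tangent bundle}
We use the following facts about a shrinking gradient K\"ahler-Ricci soliton, none of which requires a curvature bound.
\begin{itemize}
\item The potential $f$ is proper and bounded below \cite{CZ}.
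\item The scalar curvature is non-negative \cite{Chen}, and $|\Ric|\in L^{2}(\mu)$ \cite{MS}.
\item $M$ is a simply connected polarised Fano fibration \cite[Theorem 3.1 and Proposition 3.10]{SZ}. In particular, the zeros of $X$ lie in the compact fibre over the vertex of the base.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{corB}]
The Killing field $JX$ vanishes at a minimum of $f$, so the closure of its flow is a compact torus. Thus (H) holds, which proves (i).

For $(T^{1,0}M,g)$, we have $\Phi_{g}=\nabla X=\Id-\Ric\in L^{2}(\mu)$ and $K_{g}=\Id$. By Theorem \ref{mainthm}(i), this bundle is polystable of slope $1$. By \eqref{slope}, a saturated subsheaf of slope $1$ is a parallel subbundle. This proves (ii).

By uniqueness, $g$ agrees up to an automorphism with the metric of Theorem \ref{mainthm}(ii). The same holds for $\det g$ on $-K_{M}$, where $\lambda=n$. So \eqref{energy} gives
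$$\int_{M}|\Rm|^{2}\,d\mu=n+\langle2c_{2}-c_{1}^{2}\rangle,\qquad\int_{M}|\Ric|^{2}\,d\mu=n^{2}-\langle c_{1}^{2}\rangle.$$
Let $\mathcal{B}$ be the Bochner tensor and let $\mathrm{s}=\tr_{\omega}\rho_{\omega}$. The standard decomposition of a K\"ahler curvature tensor is
$$|\Rm|^{2}=|\mathcal{B}|^{2}+\frac{4}{n+2}|\Ric^{\circ}|^{2}+\frac{2\mathrm{s}^{2}}{n(n+1)}.$$
Computing the integral of $(n+1)|\Rm|^{2}-2|\Ric|^{2}$ in both ways, we find that
$$2(n+1)\langle c_{2}\rangle-(n-1)\langle c_{1}^{2}\rangle-n(n-1)=\int_{M}\Big((n+1)|\mathcal{B}|^{2}+\frac{2n}{n+2}|\Ric^{\circ}|^{2}\Big)d\mu.$$
This is non-negative. It vanishes exactly when $g$ has constant holomorphic sectional curvature. As $M$ is complete and simply connected with $\mathrm{s}\geq0$, this happens precisely for flat $\C^{n}$ and for $\mathbb{P}^{n}$.
\end{proof}

\subsection{Toric bundles}
\begin{proof}[Proof of Corollary \ref{corC}]
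A $T$-invariant saturated subsheaf of $E$ is invariant under the complexified torus, so it is determined by its fibre $W\subseteq V$ at a point of the dense orbit. Its filtrations are $W\cap V^{i}(j)$. Writing $D_{i}$ for the divisor of the facet $P_{i}$, its determinant is therefore
$$\mathcal{O}\Big(\sum_{i}a_{i}D_{i}\Big),\qquad a_{i}=\sum_{j}j\dim\frac{W\cap V^{i}(j)}{W\cap V^{i}(j+1)};$$
see \cite{Kly,Kool}. Here $\mathcal{O}(D_{i})$ is linearised so that its canonical section $\sigma_{i}$ is invariant.

For a metric $k$ on $\mathcal{O}(D_{i})$, we have $\Phi_{k}=\frac{1}{2}X\cdot\log|\sigma_{i}|^{2}$. The Poincar\'e-Lelong formula gives $\Delta_{f}\log|\sigma_{i}|^{2}=2\pi\delta_{D_{i}}-K_{k}$, where $\delta_{D_{i}}$ is the volume measure of $D_{i}$. Insert this into \eqref{parts}, with $k$ as in Proposition \ref{h0}, and let $R\to\infty$. The result is
$$\deg\mathcal{O}(D_{i})=\frac{2\pi}{\mathcal{V}}\int_{D_{i}}e^{-f}\frac{\omega^{n-1}}{(n-1)!}=d_{i}.$$
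The last equality holds because the moment map pushes the volume forms of $M$ and $D_{i}$ forward to $(2\pi)^{n}dx$ and $(2\pi)^{n-1}d\sigma$. Thus $\ell(W)$ is the slope of the subsheaf defined by $W$, and the corollary follows from Theorem \ref{mainthm}.
\end{proof}

\begin{example}\label{bccd}
Let $M$ be the blowup of $\C\times\mathbb{P}^{1}$ at a point, with the soliton constructed in \cite{BCCD}. The facets $P_{1},\ldots,P_{4}$ of its polyhedron correspond, in this order, to the inequalities
$$x_{2}\geq-1,\qquad x_{2}\leq1,\qquad x_{1}\geq-1,\qquad x_{1}+x_{2}\geq-1.$$
As computed in \cite{CCD}, $b=(2\beta,\beta)$, where $\beta\approx0.64$ is the positive root of $2(\beta-1)e^{\beta}=\beta-2$. The integrals of $e^{-\langle b,x\rangle}$ are $(e^{2\beta}-e^{\beta})/\beta^{2}$ over $P$, $e^{\beta}/(2\beta)$ over each of $P_{1}$ and $P_{2}$, and $(e^{2\beta}-e^{\beta})/\beta$ over each of $P_{3}$ and $P_{4}$. Hence
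$$(d_{1},d_{2},d_{3},d_{4})=(1-\beta,\,1-\beta,\,\beta,\,\beta).$$

Up to twisting by a line bundle, a toric bundle of rank two is given by integers $q_{i}\geq0$ and lines $L_{i}\subset\C^{2}$, with $V^{i}(j)=L_{i}$ for $0<j\leq q_{i}$. It is stable if and only if
$$\sum_{\{i\,:\,L_{i}=L\}}q_{i}d_{i}<\frac{1}{2}\sum_{i}q_{i}d_{i}\qquad\textrm{for every line $L\subset\C^{2}$}.$$
Take all $q_{i}=1$. The tangent bundle is the case in which $L_{1}=L_{2}$ and the lines are otherwise distinct, and its stability amounts to $\frac{1}{2}<\beta<1$. Any four distinct lines also give a stable bundle. Their cross-ratio therefore parametrises a family of equivariantly non-isomorphic deformations of $T^{1,0}M$, each carrying a soliton metric of finite energy.
\end{example}

\end{document}
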